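\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\dimh}{\dim_{\mathrm{hyp}}}

\begin{document}

\title{Sums of conformal fractals with arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for the main classes of non-linear conformal fractals, the dimension formula for sumsets holds with no hypothesis on the second summand. If $J$ is the Julia set of a hyperbolic rational map and does not lie in a circle, then
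\[
\dim(J+E)=\min\{2,\dim J+\dim E\}
\]
for every non-empty Borel set $E\subseteq\CC$. For arbitrary rational maps and Kleinian groups the lower bound holds with the hyperbolic dimension and the critical exponent, respectively. On the line, the corresponding formula holds for real Julia sets and for sets of continued fractions with restricted digits. These results follow from a theorem on holomorphic iterated function systems with distinct limit geometries. The proof is an entropy argument across scales: at a scale where the sum fails to fill space, it determines both summands.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}

Let $\KK$ be $\RR$ or $\CC$, let $k\in\{1,2\}$ be its real dimension, and write $\dim$ for Hausdorff dimension. Given non-empty Borel sets $X,E\subseteq\KK$, one expects that
\begin{equation}\label{eq:main}
\dim(X+E)\ge\min\{k,\dim X+\dim E\}.
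\end{equation}
The reverse inequality is automatic when the Hausdorff and box dimensions of $X$ agree. By theorems of Marstrand and Mattila, \eqref{eq:main} becomes true once $X$ is multiplied by a Lebesgue typical scalar; see \cite{Mat}. For a particular pair it can fail. The set $X$ of numbers in $[0,1]$ with base $4$ digits $0$ and $1$ has dimension $1/2$, while $\dim(X+X)=\log3/\log4$.

For sets of dynamical origin such failures should have an algebraic cause. Peres and Shmerkin \cite{PS} proved \eqref{eq:main} for self-similar sets with incommensurable ratios. Hochman and Shmerkin \cite{HS} proved it for $\times2$- and $\times3$-invariant sets, as conjectured by Furstenberg, and for pairs of regular Cantor sets under an irrationality assumption. Moreira's dimension formula \cite{Mor} covers pairs of regular Cantor sets one of which is non-linear. There are further versions for complex Cantor sets \cite{MZ}, for self-conformal measures with overlaps \cite{BKPW}, and for projections of self-conformal sets with dense rotations \cite{BrJ}. In each of these theorems \emph{both} summands look alike at all scales, and the proofs depend on this.

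\subsection{Arbitrary summands}

Non-linear fractals have no evident additive structure. It is therefore natural to ask whether they satisfy \eqref{eq:main} for \emph{every} Borel set $E$.

Two kinds of partial answer are known. If $X$ is a uniformly perfect subset of the line, then adding $X$ increases dimension by some positive amount; see Rossi and Shmerkin \cite{RS}. Secondly, \eqref{eq:main} always holds with $\dim X$ replaced by the Fourier dimension of $X$, so Salem sets have the property in question. Positive Fourier dimension is known for continued fraction sets \cite{Kau,QR}, for Schottky limit sets \cite{BD,LNP} and for hyperbolic Julia sets \cite{Lec}. However, the exponents obtained there fall short of the Hausdorff dimension.

The obstacle is that $E$ may be very irregular. It may, for instance, resemble an arithmetic progression over a long range of scales. Arguments which treat one short range of scales at a time then lose a definite amount of dimension.

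\subsection{Results}

We answer the question affirmatively for the standard examples. Throughout, $E$ is a non-empty Borel set, lines count as circles, and the point $\infty$ is discarded when forming sums. For a rational map $f$ we write $\dimh f$ for the supremum of the dimensions of its hyperbolic subsets.

\begin{thm}\label{thm:julia}
Let $f$ be a rational map of degree at least $2$, with Julia set $J$.
\begin{enumerate}
\item If $J$ is not contained in a circle, then for every $E\subseteq\CC$,
\[
\dim(J+E)\ge\min\{2,\dimh f+\dim E\}.
\]
\item If $J\subseteq\RR\cup\{\infty\}$, then for every $E\subseteq\RR$,
\[
\dim(J+E)\ge\min\{1,\dimh f+\dim E\}.
\]
\end{enumerate}
\end{thm}

When $f$ is hyperbolic, $\dimh f$ is both the Hausdorff and the box dimension of $J$ \cite{PU}, so these are equalities. Taking $E$ to be a segment in (1) shows that every orthogonal projection of $J$ has dimension at least $\min\{1,\dimh f\}$. We also get an analogue of Furstenberg's sumset conjecture in which no independence assumption is needed.

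\begin{cor}\label{cor:two}
Let $J_1,J_2$ be Julia sets of hyperbolic rational maps, possibly equal. Then $\dim(J_1+J_2)=\min\{2,\dim J_1+\dim J_2\}$, unless $J_1$ and $J_2$ lie in parallel lines. In that case $\dim(J_1+J_2)=\min\{1,\dim J_1+\dim J_2\}$.
\end{cor}

The same phenomenon occurs for M\"obius dynamics.

\begin{thm}\label{thm:klein}
Let $\Gamma$ be a non-elementary discrete subgroup of $\mathrm{PSL}_2(\KK)$, with limit set $\Lambda$ and critical exponent $\delta_\Gamma$. If $\KK=\CC$, assume that $\Lambda$ is not contained in a circle. Then for every $E\subseteq\KK$,
\[
\dim(\Lambda+E)\ge\min\{k,\delta_\Gamma+\dim E\}.
\]
\end{thm}

\begin{thm}\label{thm:cf}
Let $A$ be a finite set of at least two positive integers, and let $F_A$ be the set of numbers in $(0,1)$ whose partial quotients all lie in $A$. Then for every $E\subseteq\RR$,
\[
\dim(F_A+E)=\min\{1,\dim F_A+\dim E\}.
\]
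\end{thm}

We do not treat the case where $J$ or $\Lambda$ lies in a circle which is not a line and $E$ is an arbitrary planar set. Nor do we address whether the sum has positive measure when the dimensions add up to more than $k$.

\subsection{Limit geometries and entropy}

A \emph{holomorphic IFS over $\KK$} is a finite family $\Phi=\{\varphi_a\}_{a\in\cA}$ of maps which are holomorphic and injective near a closed disc $\overline D\subseteq\CC$ and send $\overline D$ into $D$. If $\KK=\RR$, we require that $D$ be centred on $\RR$ and that the maps be real. Let $K\subseteq\KK$ be the attractor, and write $\varphi_w=\varphi_{a_1}\circ\dots\circ\varphi_{a_n}$ for $w=a_1\dots a_n$. We call $\Phi$ \emph{non-degenerate} if $K$ is not a point and, when $\KK=\CC$, $K$ is not contained in a one-dimensional real-analytic submanifold of $D$.

Let $\cN\varphi=\varphi''/\varphi'$. For a left-infinite word $\omega=\dots a_{-2}a_{-1}$ the limit
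\[
N_\omega=\lim_{n\to\infty}\cN\varphi_{a_{-n}\dots a_{-1}}
\]
exists uniformly on $D$. It records the limit geometry of $\omega$ in the sense of Sullivan \cite{Sul}. We say that $\Phi$ has \emph{distinct limit geometries} if $N_\omega\ne N_{\omega'}$ whenever $\omega,\omega'$ end in different letters. A condition of this type was used by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} to verify exponential separation. Finally, set
\[
s(\Phi)=\inf\Big\{t>0:\sum_w\|\varphi_w'\|^t<\infty\Big\},
\]
where the sum is over all finite words and the norm is the supremum on $D$.

\begin{thm}\label{thm:ifs}
Let $\Phi$ be a non-degenerate holomorphic IFS over $\KK$ with distinct limit geometries. Then for every $E\subseteq\KK$,
\[
\dim(K+E)=\min\{k,s(\Phi)+\dim E\}.
\]
\end{thm}

No separation of the sets $\varphi_a(K)$ is assumed. When $\KK=\RR$ and $E$ is a point, compare \cite{Rap,BKT}. The theorem is deduced from a statement about measures. Given a positive probability vector $(p_a)$, let $a_1,a_2,\dots$ be independent letters with this law, and let $\nu$ be the law of the point of $K$ which they code. Let $h$ be the entropy of $(p_a)$, and let $\chi$ be the almost sure limit of $-\frac1n\log\|\varphi'_{a_1\dots a_n}\|$.

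\begin{thm}\label{thm:measure}
Let $\Phi$ be as in Theorem \ref{thm:ifs}. Let $\eta$ be a compactly supported probability measure on $\KK$ with $\eta(B_r(z))=O(r^\alpha)$ uniformly in $z$. Then $\nu*\eta$ vanishes on every Borel set of dimension less than $\min\{k,h/\chi+\alpha\}$.
\end{thm}

Here is the idea of the proof. Let $X\sim\nu$ and $Y\sim\eta$ be independent, and let $W=X+Y$. As in the method of local entropy averages \cite{HS}, we control dimension through the increments of entropy from scale to scale. Consider the finest scale at which the entropy of $W$ is not growing at the maximal rate $k$. Splitting the code of $X$ into a word $w$ and a tail gives
\[
W=\varphi_w(\theta)+Y,
\]
with $\theta$ independent of $(w,Y)$. Thus $W$ is the value of a random function at a random point of a fractal. A projection estimate shows that, at our scale, this value together with $\theta$ determines the derivatives of $\varphi_w$ at $\theta$. Since the limit geometries are distinct, the derivatives determine the last letters of $w$. We move these letters to the tail and repeat. In the end $W$ determines $X$ and $Y$, so it carries the entropy of both.

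The projection estimate is a form of Marstrand's theorem in which the slope is drawn from a fractal measure. For uniformly perfect measures of directions, Marstrand's theorem for Borel sets was recently proved by Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, after the sticky case was settled by Orponen and Shmerkin \cite{OS}. We need a single-scale version over $\RR$ and $\CC$ with a power saving, so we include a proof. It is a cancellation argument of Dolgopyat type; compare \cite{DJ}. The passage from the first derivative to higher ones is related to the restricted projection theorems in \cite{GGW,CSWZ}.

\subsection{Outline of the paper}

Section \ref{sec:not} fixes notation, and Section \ref{sec:ent} sets up a limiting form of entropy. Section \ref{sec:proj} contains the projection estimate, and Section \ref{sec:ifs} the facts we need about holomorphic IFSs. Theorems \ref{thm:measure} and \ref{thm:ifs} are proved in Section \ref{sec:proof}. Sections \ref{sec:mob} and \ref{sec:julia} contain the applications.

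\section{General notation and conventions}\label{sec:not}

Logarithms are to base $2$, and $\ln$ is the natural logarithm. We identify $\KK$ with $\RR^k$, write $\xi\cdot z=\mathrm{Re}(\bar\xi z)$, and put $e(t)=e^{2\pi it}$. The exponent conjugate to $p$ is $p'$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if also $B\lesssim A$. For $\theta\in\KK$ we define $\pi_\theta:\KK^2\to\KK$ by $\pi_\theta(u,v)=u+\theta v$. The Fourier multiplier with symbol $\psi(\xi/R)$ is denoted $\psi(\nabla/R)$.

\section{Dimension and entropy}\label{sec:ent}

Let $P_N$ be probability measures, with $N$ tending to infinity along a sequence. A \emph{variable} is a sequence $A=(A_N)$ of random variables, where $A_N$ takes at most $2^{O(N)}$ values. Its information is $-\log P_N(A_N=a)$, evaluated at $a=A_N$. We call $A$ \emph{regular} if the information divided by $N$ converges in probability to a constant, which we denote $\cH(A)$.

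\begin{lem}\label{lem:reg}
Given countably many variables, one can pass to a subsequence, and condition $P_N$ on an event of probability at least $1/N$, so that every finite tuple of them becomes regular.
\end{lem}

\begin{proof}
Enumerate the tuples and fix $m$. The normalized informations of the first $m$ tuples lie in a bounded interval with probability $1-o(1)$. Hence, on an event of probability at least some $c_m>0$, each of them lies in a fixed interval of length $1/m$. Let $P'_N$ be $P_N$ conditioned on this event. Then $P_N'\le P_N/c_m$. Also, with $P'_N$-probability at least $1-1/N$, the value $a$ taken by a given variable satisfies $P_N'(a)\ge P_N(a)/N$. So the conditioning changes information by $O(\log N)$ with high probability. Let $m$ tend to infinity slowly with $N$, and pass to a subsequence along which the intervals converge.
\end{proof}

The information exceeds the logarithm of the number of values by $u$ with probability at most $2^{-u}$. Therefore $\cH(A)=\lim H(A_N)/N$ for regular $A$, where $H$ is Shannon entropy. So $\cH$ and $\cH(A|B)=\cH(A,B)-\cH(B)$ obey the usual entropy inequalities.

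Suppose that, with probability $1-o(1)$, $A_N$ belongs to a list of at most $2^{\beta N+o(N)}$ values which depends only on $B_N$. Then $\cH(A|B)\le\beta$. When $\beta=0$ we say that $B$ \emph{determines} $A$.

For a bounded $\KK$-valued random quantity $Z$ and $t\in\RR$, let $[Z]_t$ be the dyadic cube of side $2^{-\lfloor tN\rfloor}$ containing $Z$. For $t\le t'$ we have $\cH([Z]_{t'}|[Z]_t)\le k(t'-t)$. Thus $\cH$ is Lipschitz in the precision parameters, and regularity for rational precisions implies regularity for real ones.

\section{Projections with a fractal slope}\label{sec:proj}

\subsection{Spread random variables}

\begin{defn}
Let $0<c\le1$. A $\KK$-valued random variable $\theta$ with $|\theta|\le1$ is \emph{$c$-spread} if the probability space has a refining sequence of finite partitions $\cQ_0,\cQ_1,\dots$ with the following property. For $Q\in\cQ_i$, the values of $\theta$ on $Q$ form a set of diameter at most $2^{-i}$, and $\Var(\xi\cdot\theta\,|\,Q)\ge c4^{-i}|\xi|^2$ for all $\xi\in\KK$.
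\end{defn}

\begin{lem}\label{lem:spread}
Let $\theta$ be $c$-spread.
\begin{enumerate}
\item If $Q\in\cQ_i$ and $|\xi|\ge2^i$, then $|\EE(e(\xi\cdot\theta)\,|\,Q)|\le1-c/2$.
\item There is a $c'>0$, depending only on $c$, such that $\PP(\theta\in B_r(z))=O_c(r^{c'})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $i'\ge i$ with $1/4<2^{-i'}|\xi|\le1/2$. Let $\theta,\theta'$ be independent samples conditioned on some $Q'\in\cQ_{i'}$. Since $\cos2\pi t\le1-8t^2$ for $|t|\le1/2$,
\[
|\EE(e(\xi\cdot\theta)|Q')|^2=\EE\cos(2\pi\xi\cdot(\theta-\theta'))\le1-16\Var(\xi\cdot\theta|Q')\le1-c.
\]
Now average over $Q'\subseteq Q$.

(2) Given $Q\in\cQ_i$, the bounds on diameter and variance show that $|\theta-z|\ge\sqrt c\,2^{-i-1}$ with probability at least $c/2$. So for some $i_0=i_0(c)$, the atoms of $\cQ_{i+i_0}$ on which $\theta$ comes within $2^{-i-i_0}$ of $z$ have total conditional probability at most $1-c/2$. Iterating gives the claim.
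\end{proof}

\subsection{The projection estimate}

In this subsection $\theta$ is $c$-spread, $\rho$ is a measure of mass at most $1$ on $\{|u|,|v|\le1\}\subseteq\KK^2$, and $m(r)=\sup_z\rho(B_r(z))$.

\begin{prop}\label{prop:proj}
For every $\e>0$ there are $\gamma,C>0$, depending only on $c$ and $\e$, such that the following holds. For $0<\delta<1$ and $M=\sup_{\delta\le r\le1}(\delta/r)^km(r)$,
\[
\EE\,\rho\{z:\pi_\theta\rho(B_\delta(\pi_\theta z))>\delta^{-\e}M\}\le C\delta^\gamma.
\]
\end{prop}

We first estimate a single band of frequencies.

\begin{lem}\label{lem:band}
For every $\e>0$ there are $p\in(1,2]$ and $b\ge2$, depending only on $c$ and $\e$, with the following property. If $1/2\le|\xi_0|\le2$ and $\psi$ is smooth and supported in $B_{1/b}(\xi_0)$, then for all $R\ge1$,
\[
\EE\|\psi(\nabla/R)\pi_\theta\rho\|_p^p\le C_{\psi,c,\e}\big(R^{k+\e}m(1/R)\big)^{p-1}.
\]
\end{lem}

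\begin{proof}
Let $0<\kappa<1$ and $b=2^\ell$ be parameters, and define $p$ by $p'=(4k/c)\ln(2b)$. Let $\mathcal I_j$, $j\ge0$, be nested partitions of $\KK$ into cubes of side $\kappa b^j/R$. We position them so that one cube contains the unit ball as soon as the side is at least $3$. Let $v_I$ be the lowest corner of $I$. For a Borel function $g$ on $\KK$ with $|g|\le1$, put
\[
f_{I,g,\theta}=\psi(\nabla/R)\,\pi_\theta\big(1_I(v)g(v)\rho\big),
\qquad
D_j=\sup_g\Big(\EE\sum_{I\in\mathcal I_j}\|f_{I,g,\theta}\|_p^p\Big)^{1/p}.
\]
The kernel of $\psi(\nabla/R)$ decays rapidly at scale $1/R$. For $I\in\mathcal I_0$, the set where $v\in I$ and $\pi_\theta(u,v)$ lies in a given cube of side $1/R$ has diameter $O(1/R)$. Hence $\|f_{I,g,\theta}\|_\infty\lesssim R^km(1/R)$. Also $\sum_I\|f_{I,g,\theta}\|_1\lesssim1$, so
\begin{equation}\label{eq:base}
D_0^p\lesssim(R^km(1/R))^{p-1}.
\end{equation}

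\textbf{Step 1: exponential sums.} Fix $j$, $Q\in\cQ_{j\ell}$ and $I\in\mathcal I_{j+1}$. For the cubes $I'\in\mathcal I_j$ inside $I$ we have $R(v_{I'}-v_I)=\kappa b^jn$, where $n$ runs over $\{0,\dots,b-1\}^k$. For $n\in\mathbb Z^k\subseteq\KK$ with $\|n\|_\infty<b$, let
\[
\phi(n)=\EE\big(e(-\kappa b^j\xi_0\cdot\theta n)\,\big|\,Q\big).
\]
By Lemma \ref{lem:spread}, $|\phi(n)|\le1-c/2$ if $|n|\ge2/\kappa$. Therefore
\[
\sum_n|\phi(n)|^{p'/2}\le(5/\kappa)^k+(2b)^ke^{-cp'/4}\le S:=2(5/\kappa)^k.
\]
Let $z_n$ be complex numbers. By Young's inequality, $\sum|z_nz_{n'}\phi(n-n')|\le S^{2/p'}\|z\|_p^2$. Expanding the second moment and using $p\le2$, we obtain
\begin{equation}\label{eq:HY}
\EE\Big(\Big|\sum_{I'\subseteq I}z_{I'}\,e\big(-R\xi_0\cdot\theta(v_{I'}-v_I)\big)\Big|^p\,\Big|\,Q\Big)\le S^{p/p'}\sum_{I'\subseteq I}|z_{I'}|^p.
\end{equation}

\textbf{Step 2: passing from $j$ to $j+1$.} Let $\theta'$ be a copy of $\theta$ which is conditionally independent of it given $\cQ_{j\ell}$. Put $\tau=\theta-\theta'$, so that $|\tau|\le b^{-j}$. For $v\in I'\subseteq I$ and $\zeta\in B_{1/b}(\xi_0)$,
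\[
R\zeta\cdot\theta v=R\zeta\cdot\theta'v+R\zeta\cdot\tau v_I+R\xi_0\cdot\tau(v_{I'}-v_I)+\Xi,
\]
where
\[
\Xi=R(\zeta-\xi_0)\cdot\tau(v_{I'}-v_I)+R\zeta\cdot\tau(v-v_{I'}).
\]
In real coordinates, $\Xi=\kappa\sum_{l=1}^L\alpha_l(\tau)\beta_l(\zeta)g_l(v)$ with $L\le16$. The factors are as follows:
\begin{itemize}
\item $\pm\alpha_l$ is a coordinate of $b^j\tau$;
\item $\beta_l$ is a coordinate of $b(\zeta-\xi_0)$ or of $\zeta$;
\item $g_l$ is a coordinate of $R(v_{I'}-v_I)/\kappa b^{j+1}$ or of $R(v-v_{I'})/\kappa b^j$.
\end{itemize}
Thus $|\alpha_l|,|g_l|\le1$, and $g_l$ is a function of $v$ alone. By Bernstein's inequality, $\beta_l(\nabla/R)$ has $L^p$ norm at most an absolute constant on functions with spectrum in $RB_{1/b}(\xi_0)$.

Expand $e(-\Xi)$ in its power series. For $\mathbf l=(l_1,\dots,l_q)$ write $\alpha_{\mathbf l}=\alpha_{l_1}\cdots\alpha_{l_q}$, and define $\beta_{\mathbf l}$ and $g_{\mathbf l}$ likewise. Then the translate $f_{I,g,\theta}(\,\cdot+\tau v_I)$ equals
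\[
\sum_{q\ge0}\frac{(-2\pi i\kappa)^q}{q!}\sum_{\mathbf l\in\{1,\dots,L\}^q}\alpha_{\mathbf l}(\tau)\,\beta_{\mathbf l}(\nabla/R)\sum_{I'\subseteq I}e\big(-R\xi_0\cdot\tau(v_{I'}-v_I)\big)f_{I',gg_{\mathbf l},\theta'}.
\]
Take the $L^p$ norm jointly in $(\theta,\theta')$, $I$ and the space variable. For fixed $\theta'$ and a fixed point in space, \eqref{eq:HY} applies to the innermost sum, so the norm of that sum is at most $S^{1/p'}D_j$. By the triangle inequality,
\[
D_{j+1}\le e^{C_0\kappa}S^{1/p'}D_j
\]
for an absolute constant $C_0$.

\textbf{Step 3: choice of parameters.} We have $(e^{C_0\kappa}S^{1/p'})^{p'}=(2b)^{4kC_0\kappa/c}S$. Choose $\kappa$ so that $4kC_0\kappa/c\le\e/2$, and then $b$ so large that this quantity is at most $b^\e$. Then $D_j^p\le b^{\e j(p-1)}D_0^p$. Take the least $j$ with $\kappa b^j\ge3R$ and $g=1$, and use \eqref{eq:base}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
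Apply the lemma with $\e/3$. Fix a non-negative Schwartz function $\Psi$ with compactly supported Fourier transform and $\Psi\ge1$ on $B_2(0)$. Let $\Psi_\delta=\delta^{-k}\Psi(\cdot/\delta)$.

A smooth partition of unity splits $\pi_\theta\rho*\Psi_\delta$ into a part with bounded frequencies and $O(1+\log(1/\delta))$ bands as in the lemma, with $R\lesssim1/\delta$ and finitely many symbols $\psi$. The first part has $L^p$ norm $O(m(1))$. Since $R^km(1/R)\lesssim\delta^{-k}M$ for $1\le R\lesssim1/\delta$,
\[
\EE\|\pi_\theta\rho*\Psi_\delta\|_p^p\lesssim(\delta^{-k-2\e/3}M)^{p-1}.
\]
For any measure $\mu$ on $\KK$,
\[
\int\mu(B_\delta(z))^{p-1}\,d\mu(z)\lesssim\delta^{-k}\int\mu(B_{2\delta}(z))^p\,dz\le\delta^{k(p-1)}\|\mu*\Psi_\delta\|_p^p.
\]
Markov's inequality now gives the result with $\gamma=(p-1)\e/3$.
\end{proof}

\section{Holomorphic iterated function systems}\label{sec:ifs}

Let $\Phi$ be non-degenerate. Fix $z_0\in K$ and a smaller concentric disc $D_0\subset D$ containing all the sets $\varphi_a(\overline D)$. By the Schwarz lemma and Koebe's theorem, $\|\varphi_w'\|$ decays exponentially in $|w|$. Moreover, for $z\in D_0$ and $i\ge1$,
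\begin{equation}\label{eq:dist}
|\varphi_w'(z)|\asymp\|\varphi_w'\|\asymp\diam\varphi_w(K),\qquad|\varphi_w^{(i)}(z)|=O_i(\|\varphi_w'\|).
\end{equation}
The chain rule reads
\begin{equation}\label{eq:chain}
\cN\varphi_{wv}=(\cN\varphi_w\circ\varphi_v)\,\varphi_v'+\cN\varphi_v.
\end{equation}
It shows that the functions $\cN\varphi_w$ are uniformly bounded and that $N_\omega$ exists and is continuous in $\omega$. It also shows that $N_{\omega a}=N_{\omega'a}$ implies $N_\omega=N_{\omega'}$. So if $\Phi$ has distinct limit geometries, then $\omega\mapsto N_\omega$ is injective, and the iterates $\Phi^n=\{\varphi_w:|w|=n\}$ have distinct limit geometries too.

\begin{lem}\label{lem:nuspread}
There is a $c>0$ such that, for $X\sim\nu$ and every word $v$, the random variable $(\varphi_v(X)-\varphi_v(z_0))/\diam\varphi_v(K)$ is $c$-spread.
\end{lem}

\begin{proof}
Let $\cQ_i$ consist of the cylinders given by the minimal words $u$ with $\diam\varphi_{vu}(K)\le2^{-i}\diam\varphi_v(K)$. By minimality and \eqref{eq:dist}, the two sides are comparable. So it suffices to bound $\Var(\xi\cdot L(X))$ from below, for $|\xi|=1$ and $L=(\varphi_w-\varphi_w(z_0))/\varphi_w'(z_0)$.

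These maps form a normal family on $D$, and their limits are univalent. If there were no positive lower bound, $\xi\cdot L$ would be constant on $K$ for some such limit $L$ and some unit $\xi\in\KK$. This contradicts non-degeneracy.
\end{proof}

\begin{lem}\label{lem:decode}
Suppose that $\Phi$ has distinct limit geometries. Then there are $r_0,n_0,C_1$ with the following property. Let $|w|=|w'|=n$, let $z\in K$, and let $0\le l\le n-n_0$. If
\[
|\varphi_w^{(i)}(z)-\varphi_{w'}^{(i)}(z)|\le C_1^{-l-1}|\varphi_w'(z)|\qquad\text{for }1\le i\le r_0,
\]
then $w$ and $w'$ have the same last $l$ letters.
\end{lem}

\begin{proof}
The triples $(\omega,\omega',z)$, with $z\in K$ and $\omega,\omega'$ ending in different letters, form a compact set. For each of them, some derivative of $N_\omega-N_{\omega'}$ is non-zero at $z$. Hence there are $r_0\ge2$, $n_0$ and $c_0>0$ with the following property. If $u,u'$ have length at least $n_0$ and end in different letters, then the $(r_0-2)$-jet of $G=\cN\varphi_u-\cN\varphi_{u'}$ has norm at least $c_0$ at every point of $K$.

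Suppose the conclusion fails. Then $w=uv$ and $w'=u'v$, with $u,u'$ as above and $|v|<l$. By \eqref{eq:chain},
\[
\cN\varphi_w-\cN\varphi_{w'}=(G\circ\varphi_v)\varphi_v'.
\]
By \eqref{eq:dist}, the $(r_0-2)$-jet of this function at $z$ is obtained from $(\varphi_v'(z)^{i+1}G^{(i)}(\varphi_vz))_i$ by a unipotent triangular matrix with bounded entries. Its norm is therefore $\gtrsim|\varphi_v'(z)|^{r_0-1}\ge c_1^l$, for a constant $c_1>0$. On the other hand, the hypothesis and \eqref{eq:dist} show that this norm is $O(C_1^{-l-1})$. This is a contradiction if $C_1$ is large.
\end{proof}

\section{The dimension of the sum}\label{sec:proof}

\subsection{The critical scale}

We begin the proof of Theorem \ref{thm:measure}. Let $X\sim\nu$ be coded by $a_1a_2\dots$, let $Y\sim\eta$ be independent of the letters, and let $\PP$ be the underlying probability. Suppose, for a contradiction, that $X+Y$ lies with positive probability in a set of dimension less than $\beta$, where
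\[
\beta<\min\{k,h/\chi+\alpha\}.
\]
By Egorov's theorem, this event contains an event $\Omega_0$ of positive probability on which $-\frac1n\log(p_{a_1}\cdots p_{a_n})\to h$ and $-\frac1n\log\|\varphi'_{a_1\dots a_n}\|\to\chi$ uniformly.

Cover the set by arbitrarily small dyadic cubes, such that the $\beta$-th powers of their sides have sum at most $1$. We find arbitrarily large $N$ for which the following event has probability at least $N^{-2}$: $\Omega_0$ occurs, and $X+Y$ lies in one of at most $2^{\beta N}$ given cubes of side $2^{-N}$. Let $P_N$ be $\PP$ conditioned on this event. From now on we replace $Y$ by the lowest corner of $[Y]_1$, and we put $W=X+Y$.

All the variables introduced below are indexed by rational parameters, so they form a countable family. Applying Lemma \ref{lem:reg}, we may assume that all their tuples are regular. We still have $P_N\le N^3\PP$, and $P_N$ is carried by $\Omega_0$. The bound on $P_N$ has two consequences.
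\begin{itemize}
\item[(P1)] Variables which are independent under $\PP$ have mutual information at most $3\log N$ under $P_N$.
\item[(P2)] For any variable $B$, with $P_N$-probability at least $1-1/N$ we have $P_N(\cdot|B)\le N^4\PP(\cdot|B)$.
\end{itemize}
For (P1), mutual information is at most the relative entropy with respect to any product law. For (P2), use the fact that $P_N(B=b)\ge\PP(B=b)/N$ with the stated probability.

Let $g(t)=\cH([W]_t)$. The function $g(t)-kt$ is continuous and non-increasing. Also $g(0)=0$ and $g(1)\le\beta<k$. Let $x\in(0,1]$ be the least number with
\begin{equation}\label{eq:defx}
g(1)=g(x)+k(1-x).
\end{equation}
Then
\begin{equation}\label{eq:record}
\cH([W]_x\,|\,[W]_t)<k(x-t)\qquad\text{for all }0\le t<x.
\end{equation}
We will show that $g(x)\ge(h/\chi+\alpha)x$. By \eqref{eq:defx}, this contradicts $g(1)\le\beta$.

\subsection{Splitting the code}

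Let $n(y)=\lfloor yN/\chi\rfloor$, and write $a(y,y')=a_{n(y)+1}\dots a_{n(y')}$. On $\Omega_0$ we have
\[
\|\varphi'_{a(y,y')}\|=2^{-(y'-y)N+o(N)}.
\]
Put $T_y=a(y,5)$. Fix a rational $y\in(0,x)$, let $\theta$ be the point coded by the letters after position $n(y)$, and set
\[
w=a(0,y),\qquad Z=(w,Y),\qquad T=T_y,\qquad F=\varphi_w+Y.
\]
Then $W=F(\theta)$, and the function $F$ depends only on $Z$. The word $T$ locates $\theta$ to within $2^{-4N+o(N)}$.

For rational $0<j<2$, let $v_j=a(y,y+j)$ and $\theta_j=\varphi_{v_j}(z_0)$, so that $|\theta-\theta_j|\le2^{-jN+o(N)}$. By (P1), if $A$ and $B$ are functions of $(Z,v_j)$ and $B$ includes $v_j$, then
\begin{equation}\label{eq:indep}
\cH(A|B,T)=\cH(A|B).
\end{equation}

Fix a rational $j_0$ with $0<j_0\le(x-y)/2r_0$, and an integer $r\ge3/j_0$. Define
\[
\cJ(t,j)=\big([F^{(i)}(\theta)]_{t-ij}\big)_{0\le i\le r},\qquad
\cJ^\circ(t,j)=\big([F^{(i)}(\theta_j)]_{t-ij}\big)_{0\le i\le r}.
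\]
Both record $F$ to precision $2^{-tN}$ on a disc of radius about $2^{-jN}$. The variable $\cJ(t,j)$ becomes finer as $j$ decreases. If $j\ge j_0$ and $t\le2$, then Taylor's formula shows that, given $T$, each of $\cJ(t,j)$ and $\cJ^\circ(t,j)$ determines the other. The remainder is negligible because $rj\ge3$. The same holds if the entries with $i=0$ are omitted from both. Note that $\cJ^\circ(t,j)$ is a function of $(Z,v_j)$.

Our goal is the following statement.

\begin{prop}\label{prop:jets}
$\cH(\cJ(x,j_0)\,|\,[W]_x,T)=0$.
\end{prop}

To prove it, fix a small rational $\e>0$ and a rational $t>0$ with
\[
3\e\le x-t\le4\e.
\]
In the next two subsections $j$ is a rational number in $[j_0,1]$.

\subsection{The first derivative}

\begin{lem}\label{lem:first}
$\cH\big([F'(\theta)]_{t-j+\e}\,\big|\,\cJ(t,j),[W]_x,T\big)=0$.
\end{lem}

\begin{proof}
\textbf{Step 1: linearization.} Let $v=v_{j+2\e}$, $\theta^\circ=\theta_{j+2\e}$ and $B=(\cJ^\circ(t,j),v)$. For each value of $B$, fix a function $G$ which occurs as $F$ at some point of $\Omega_0$ with this value of $B$. By Taylor's formula,
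\begin{equation}\label{eq:FG}
|(F-G)^{(i)}|\le2^{-(t-ij)N+o(N)}\qquad(i=0,1,2)
\end{equation}
on the segment joining $\theta^\circ$ to $\theta$. Put $\lambda=\diam\varphi_v(K)=2^{-(j+2\e)N+o(N)}$ and
\[
\vartheta=(\theta-\theta^\circ)/\lambda,\qquad U=(F-G)(\theta^\circ),\qquad V=\lambda(F-G)'(\theta^\circ).
\]
Then $U$ and $V$ are functions of $(Z,v)$, and $|U|,|V|\le1$ for large $N$. Since $t+4\e\ge x$,
\begin{equation}\label{eq:lin}
W=G(\theta)+U+\vartheta V+O(2^{-xN+o(N)}).
\end{equation}
For $0\le\tau\le x$ define
\[
h_0(\tau)=\cH([U]_\tau,[V]_\tau\,|\,B),\qquad h_1(\tau)=\cH([W]_\tau\,|\,B,T).
\]
By \eqref{eq:indep} and \eqref{eq:lin},
\begin{equation}\label{eq:diff}
h_0(\tau)-h_1(\tau)=\cH([U]_\tau,[V]_\tau\,|\,[W]_\tau,B,T)\ge0.
\end{equation}

\textbf{Step 2: applying the projection estimate.} We claim that
\begin{equation}\label{eq:claim}
h_1(x)\ge m_0:=\min_{0\le\tau\le x}\big(h_0(\tau)+k(x-\tau)\big).
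\end{equation}
Fix a small $\e'>0$, and a finite subset of $[0,x]$ which contains $0$ and $x$ and has gaps at most $\e'$. Given $B$, call a value of $([U]_x,[V]_x)$ \emph{typical} if, for each $\tau$ in this finite set, the corresponding value of $([U]_\tau,[V]_\tau)$ has conditional $P_N$-probability between $2^{-(h_0(\tau)+\e')N}$ and $2^{-(h_0(\tau)-\e')N}$. By regularity, the value taken is typical with probability $1-o(1)$.

Let $\rho_B$ be the $P_N$-law of $(U,V)$ given $B$, restricted to the typical cubes, and let $\delta=2^{-(x-\e')N}$. For this measure, the quantity $M$ in Proposition \ref{prop:proj} is at most $2^{-(m_0-O(\e'))N}$.

Suppose that $(Z,v)$ is drawn from $P_N$ and the later letters are drawn independently from $\PP$. By Lemma \ref{lem:nuspread}, $\vartheta$ is then $c$-spread and independent of $(U,V)$, given $B$. Proposition \ref{prop:proj}, with $\e'$ in place of $\e$, shows that the following holds outside an event of probability exponentially small in $N$: either $(U,V)$ lies in an atypical cube, or
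\begin{equation}\label{eq:tube}
\rho_B\{(u',v'):|u'+\vartheta v'-U-\vartheta V|\le\delta\}\le2^{-(m_0-O(\e'))N}.
\end{equation}
By (P2), applied to $(Z,v)$, it follows that \eqref{eq:tube} holds with $P_N$-probability $1-o(1)$.

Fix a value of $([W]_x,B,T)$ taken at some point of $\Omega_0$ where \eqref{eq:tube} holds. By \eqref{eq:lin}, every cube $([U]_x,[V]_x)$ which occurs together with this value lies inside the set in \eqref{eq:tube}. Each typical cube has mass at least $2^{-(h_0(x)+\e')N}$. So at most $2^{(h_0(x)-m_0+O(\e'))N}$ typical cubes occur. By \eqref{eq:diff},
\[
h_0(x)-h_1(x)\le h_0(x)-m_0+O(\e').
\]
Letting $\e'\to0$ gives \eqref{eq:claim}.

\textbf{Step 3: using the choice of $x$.} Let $\tau$ attain the minimum in \eqref{eq:claim}. Since $h_0\ge h_1$,
\[
k(x-\tau)\le h_1(x)-h_1(\tau)\le\cH([W]_x|[W]_\tau).
\]
By \eqref{eq:record}, this forces $\tau=x$. Hence $h_1(x)=h_0(x)$, and \eqref{eq:diff} gives $\cH([V]_x\,|\,[W]_x,B,T)=0$.

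Given $B$, the cube $[V]_x$ locates $(F-G)'(\theta^\circ)$ to within $2^{-(x-j-2\e)N+o(N)}$, and $x-j-2\e\ge t-j+\e$. By \eqref{eq:FG}, replacing $\theta^\circ$ by $\theta$ changes $(F-G)'$ by at most $2^{-(t-j+2\e)N+o(N)}$. So $([V]_x,B,T)$ determines $[F'(\theta)]_{t-j+\e}$. Finally, $(\cJ(t,j),T)$ determines $B$.
\end{proof}

\subsection{Higher derivatives}

The next lemma recovers $F'$ on a disc from its values at several points.

\begin{lem}\label{lem:interp}
$\cH\big(\cJ(t,j-\e/r)\,\big|\,\cJ(t,j),T\big)\le r\,\cH\big([F'(\theta)]_{t-j+\e}\,\big|\,\cJ(t,j),T\big)$.
\end{lem}

\begin{proof}
Let
\[
B=(\cJ^\circ(t,j),v_j),\qquad A=\big([F^{(i)}(\theta_j)]_{t+\e-ij}\big)_{1\le i\le r}.
\]
Since $t-i(j-\e/r)\le t+\e-ij$ for $i\le r$, the triple $(A,B,T)$ determines $\cJ(t,j-\e/r)$. Thus the left side is at most $\cH(A|B)$.

Draw $(Z,v_j)$ from $P_N$. Then draw $r$ conditionally independent copies of the remaining letters, also from $P_N$. This gives words $T^1,\dots,T^r$ and points $\theta^1,\dots,\theta^r$. By (P2) and Lemmas \ref{lem:nuspread} and \ref{lem:spread}(2), with probability $1-o(1)$ the mutual distances of these points are $2^{-jN+o(N)}$.

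At these points, $F'$ agrees with its Taylor polynomial of degree $r-1$ about $\theta_j$, up to an error $2^{-3N+o(N)}$. By Lagrange interpolation, the words $T^l$ and the cubes $[F'(\theta^l)]_{t-j+\e}$, for $1\le l\le r$, determine $A$. Therefore, with $I$ denoting mutual information,
\[
H(A|B)\le I(Z;T^1,\dots,T^r\,|\,v_j)+\sum_{l=1}^rH\big([F'(\theta^l)]_{t-j+\e}\,\big|\,B,T^l\big)+o(N).
\]
By conditional independence, the first term on the right is at most $rI(Z;T|v_j)$, which is $o(N)$ by (P1). Each $(Z,T^l,\theta^l)$ has the law of $(Z,T,\theta)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jets}]
Let $u(j)=\cH([W]_x\,|\,\cJ(t,j),T)$. This function is non-decreasing in $j$. Since $\cJ(t,j)$ includes $[W]_t$, it takes values in $[0,4k\e]$.

The variable $\cJ(t,j-\e)$ refines $\cJ(t,j)$ and includes $[F'(\theta)]_{t-j+\e}$. By Lemma \ref{lem:first}, the entropy of this cube given $(\cJ(t,j),T)$ equals its conditional mutual information with $[W]_x$. Hence
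\[
\cH\big([F'(\theta)]_{t-j+\e}\,\big|\,\cJ(t,j),T\big)\le u(j)-u(j-\e).
\]
By Lemma \ref{lem:interp},
\[
\cH\big(\cJ(t,j-\e/r)\,\big|\,\cJ(t,j),T\big)\le r\big(u(j)-u(j-\e)\big).
\]
Sum this over the numbers $j=1,\,1-\e/r,\,1-2\e/r,\dots$ which are at least $j_0$. They form $r$ progressions with step $\e$, and along each the right side telescopes. Thus
\[
\cH(\cJ(t,j_0)\,|\,\cJ(t,1),T)\le4kr^2\e.
\]
The derivatives of $F$ are bounded and $t<1$, so $[W]_x$ determines $\cJ(t,1)$. Now let $\e\to0$, so that $t\to x$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:measure} and \ref{thm:ifs}}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
For $1\le i\le r_0$, the variable $\cJ(x,j_0)$ locates $\varphi_w^{(i)}(\theta)$ to within $O(2^{-yN-(x-y)N/2})$. Also $|\varphi_w'(\theta)|=2^{-yN+o(N)}$. By Lemma \ref{lem:decode}, there is a $c_2>0$, depending only on $\Phi$ and $\chi$, such that $(\cJ(x,j_0),T_y)$ determines $a(y',y)$ for all rational $y'\in[0,y)$ with $y-y'\le c_2(x-y)$. Proposition \ref{prop:jets} therefore gives
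\[
\cH(T_{y'}\,|\,[W]_x,T_y)=0
\]
for such $y'$.

This holds for every rational $y\in(0,x)$. Starting from any such $y$, we reach $0$ in finitely many steps, so $\cH(T_0\,|\,[W]_x,T_y)=0$. The word $T_0$ includes $w=a(0,y)$, and $(T_0,[W]_x)$ determines $[Y]_x$. Using (P1), we obtain
\[
g(x)\ge\cH([W]_x\,|\,T_y)\ge\cH(w,[Y]_x\,|\,T_y)=\cH(w,[Y]_x).
\]
Each value of $(w,[Y]_x)$ taken on $\Omega_0$ has $\PP$-probability at most $2^{-(hy/\chi+\alpha x)N+o(N)}$. Since $P_N\le N^3\PP$, it follows that $g(x)\ge hy/\chi+\alpha x$. Letting $y\to x$ gives the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ifs}]
The upper box dimension of $K$ is at most $s(\Phi)$, which gives the upper bound.

For the lower bound, let $0<t<s(\Phi)$. The sums $S_n=\sum_{|w|=n}\|\varphi_w'\|^t$ are unbounded. Give $\Phi^n$ the weights $p_w=\|\varphi_w'\|^t/S_n$. By \eqref{eq:dist}, the resulting entropy and exponent satisfy
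\[
h\ge t\chi+\log S_n-O(1).
\]
Hence $h/\chi\ge t$ for a suitable $n$. Apply Theorem \ref{thm:measure} to $\Phi^n$ and a Frostman measure on a compact subset of $E$, or a point mass if $\dim E=0$. Then let $t\to s(\Phi)$.
\end{proof}

In the applications we use the following evident facts. The number $s(\Phi)$ does not change under iteration, and does not decrease when maps are added. Also, $s(\Phi)\ge t$ whenever $\sum_a\inf_D|\varphi_a'|^t\ge1$.

\section{Continued fractions and Kleinian groups}\label{sec:mob}

If the $\varphi_a$ are M\"obius maps, then $N_\omega(z)=-2/(z-q_\omega)$, where $q_\omega$ is the limit of the poles of $\varphi_{a_{-n}\dots a_{-1}}$.

\begin{proof}[Proof of Theorem \ref{thm:cf}]
The maps $\varphi_a(z)=1/(a+z)$, $a\in A$, form a holomorphic IFS over $\RR$ on the disc $|z-1|<3/2$, with attractor $F_A$. Here $-q_\omega$ is the continued fraction $[a_{-1};a_{-2},\dots]$, so the limit geometries are distinct. Apply Theorem \ref{thm:ifs}, first to a point and then to $E$.
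\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klein}]
Fix $0<t<\delta_\Gamma$. It suffices to find $\Phi\subseteq\Gamma$ which satisfies the hypotheses of Theorem \ref{thm:ifs} and has $s(\Phi)\ge t$, since its attractor then lies in $\Lambda$. The construction is in the manner of \cite{BJ}.

Fix a point $o$ of hyperbolic space. For $\gamma\in\Gamma$ with $R\le d(o,\gamma o)<R+1$, let $\gamma^\pm$ be the endpoint of the ray from $o$ through $\gamma^{\pm1}o$. Outside a ball of fixed radius about $\gamma^-$, the map $\gamma$ has spherical derivative $\asymp e^{-R}$ and takes values within $O(e^{-R})$ of $\gamma^+$. The same holds for $\gamma^{-1}$ with the signs exchanged. By discreteness, any ball of radius $e^{-R}$ contains $\gamma^-$ for only $O(1)$ such $\gamma$.

By compactness, there are $t'>t$, points $p,q\in\Lambda$, a sequence $R\to\infty$, and sets $\Gamma_R$ of at least $e^{t'R}$ such elements, on which $(\gamma^+,\gamma^-)\to(p,q)$ uniformly. Choose a disc $D\subseteq\CC$ centred on $\Lambda$, with $q\notin\overline D$. Choose $g_1,\dots,g_4\in\Gamma$ such that the points $g_ip$ are distinct, lie in $D$ and, if $\KK=\CC$, do not lie on a circle. This is possible because $\Gamma p$ is dense in $\Lambda$. Indeed, if $\Lambda\cap D$ lay in a circle then so would $\Lambda$, as one sees by applying a loxodromic element whose repelling point is in $D$.

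Pass to a positive proportion of $\Gamma_R$ on which the points $\gamma^-$ are $Ce^{-R}$-separated, where $C$ is a large constant. Let $\Phi$ consist of the maps $g_{i(\gamma)}\gamma$, where $i(\gamma)$ takes all four values. For large $R$ this is a holomorphic IFS on $D$, and $s(\Phi)\ge t$.

The discs $\varphi_a^{-1}(\widehat\CC\setminus D)$ lie within $O(e^{-R})$ of the corresponding points $\gamma^-$, so they are disjoint. The disc indexed by $a_{-1}$ contains $q_\omega$. Hence the limit geometries are distinct.

Finally, $K$ has points close to each $g_ip$, so it is not a point and, if $\KK=\CC$, it lies on no circle. Suppose that $K$ lay on a real-analytic curve. The germ of this curve at the fixed point in $D$ of some $\varphi_a$ would be $\varphi_a$-invariant. It would thus be straight in the M\"obius coordinate which linearizes $\varphi_a$, and $K$ would lie on a circle. So $\Phi$ is non-degenerate.
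\end{proof}

\section{Julia sets}\label{sec:julia}

\subsection{Preliminaries}

We use three known results about a rational map $f$ with Julia set $J$.
\begin{enumerate}
\item[(J1)] The number $\dimh f$ is the supremum of the dimensions of the attractors of finite systems of univalent inverse branches of iterates of $f$, which map a domain compactly into itself and have disjoint images. See \cite{Rem} and \cite{PU}.
\item[(J2)] If a non-empty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle \cite{EvS}.
\item[(J3)] (Levin \cite{Lev}; see also \cite{LP}.) Suppose that $J$ is not the sphere, a circle or a circular arc, and let $D_0$ be a disc centred on $J$. Then any normal family of holomorphic maps $\sigma:D_0\to\widehat\CC$ with $\sigma^{-1}(J)=J\cap D_0$, having no constant limit, is finite.
\end{enumerate}
Theorem \ref{thm:julia} is trivial if $J$ has interior in $\KK$. We may therefore assume that (J3) applies.

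\begin{lem}\label{lem:levin}
Let $\Phi$ be a holomorphic IFS on a disc centred on $J$, consisting of at least two distinct inverse branches of one iterate $g$ of $f$. Then $\Phi$ has distinct limit geometries.
\end{lem}

\begin{proof}
For a left-infinite word $\omega$, let $\omega|n$ be its last $n$ letters, and let $\omega^n$ be what remains when they are deleted. Let $L_\omega$ be the limit of $(\varphi_{\omega|n}-\varphi_{\omega|n}(z_0))/\varphi'_{\omega|n}(z_0)$. It is univalent on $D$, and $\cN L_\omega=N_\omega$.

Suppose that $N_\omega=N_{\omega'}$, where $\omega$ and $\omega'$ end in letters $a\ne a'$. By \eqref{eq:chain}, for all $n,m$ there is an affine map $A$ with
\[
A\circ L_{\omega^n}\circ\varphi_{\omega|n}=L_{\omega'^m}\circ\varphi_{\omega'|m},
\qquad|A'|\asymp\|\varphi'_{\omega'|m}\|/\|\varphi'_{\omega|n}\|.
\]
Let $m=m(n)$ be the least integer for which the last ratio is at most a small constant $\kappa$. Then $|A'|\asymp\kappa$. The set $A(L_{\omega^n}(D_0))$ has diameter $O(\kappa)$ and meets $L_{\omega'^m}(D_0)$. So by Koebe's theorem,
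\[
\sigma_n=L_{\omega'^m}^{-1}\circ A\circ L_{\omega^n}
\]
is a well defined univalent map $D_0\to D$, with $|\sigma_n'|\asymp\kappa$.

We have $\sigma_n\circ\varphi_{\omega|n}=\varphi_{\omega'|m}$. By analytic continuation, $g^m\circ\sigma_n=g^n$ on $D_0$. In particular $\sigma_n^{-1}(J)=J\cap D_0$. By (J3), $\sigma_n=\sigma_{n'}$ for some $n<n'$ with $m=m(n)<m'=m(n')$.

Then $g^{n'}=g^{m'}\circ\sigma_n=g^{m'-m+n}$, so $n'-n=m'-m$. It follows that $g^{m'-1}\circ\sigma_{n'}=g^{n'-1}$. Composing on the right with $\varphi_{\omega|n'}$ gives $\varphi_{a'}=\varphi_a$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:julia} and Corollary \ref{cor:two}}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
Fix $0<t<\dimh f$. By (J1), there is a system $\{\varphi_a\}$ of inverse branches with disjoint images and with $s>t$. We may take its domain to be a round disc $D\subseteq\CC$ centred on $J$. To arrange this, choose a small disc about a finite fixed point of one map $\varphi_1$, and use the maps $\varphi_1^l\circ\varphi_w$ with $l$ fixed and $|w|$ equal to a large constant.

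For each $m$, consider the compositions $\varphi_w$ which are inverse branches of $f^m$. The sums of $\|\varphi_w'\|^t$ over these families are unbounded in $m$. So one of the families, say $\Phi_1$, has $s(\Phi_1)\ge t$. Its attractor $K_1\subseteq J$ is a Cantor set.

In case (2), $f$ and the branches are real, and $\Phi_1$ is non-degenerate over $\RR$. Lemma \ref{lem:levin} and Theorem \ref{thm:ifs} give the result on letting $t\to\dimh f$. The same applies in case (1) if $\Phi_1$ is non-degenerate over $\CC$.

Otherwise $K_1$ lies on a real-analytic curve $\gamma$. Take $\varphi\in\Phi_1$, with fixed point $p$. Since $K_1$ accumulates at $p$, the germ of $\gamma$ at $p$ is $\varphi$-invariant. In a small linearizing neighbourhood of $p$, it is therefore a diameter. By (J2), this neighbourhood contains a disc $B$ which meets $J$ and avoids $\gamma$.

Some iterate of $f$ maps $B$ over $J$, and some point of $K_1$ is not a critical value of this iterate. Composing a local inverse at that point with a long word in $\Phi_1$, we get an inverse branch $\varphi_*$ of some $f^{m_*}$ with $\varphi_*(\overline D)\subseteq B$. Let
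\[
\Phi=\Phi_1^{m_*}\cup\{\varphi_*^m\},
\]
where $\Phi_1$ consists of branches of $f^m$. Then $\Phi$ consists of inverse branches of $f^{mm_*}$, and $s(\Phi)\ge t$.

The attractor of $\Phi$ contains $K_1$ and a point of $B$. It also contains the images of that point under the powers of $\varphi^{m_*}$, which converge to $p$ and avoid $\gamma$. Any real-analytic curve containing $K_1$ agrees with $\gamma$ near $p$, so $\Phi$ is non-degenerate. We conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
The upper bounds hold because Hausdorff and box dimension agree for $J_1$. If one of the sets does not lie in a circle, apply Theorem \ref{thm:julia}(1). If they lie in parallel lines, conjugate by affine maps with the same linear part and apply Theorem \ref{thm:julia}(2).

In the remaining case both sets lie on circles, and there are points $z_i\in J_i$ at which the tangents are not parallel. Addition is then bi-Lipschitz on $J_1\times J_2$ near $(z_1,z_2)$. Every neighbourhood of $z_i$ in $J_i$ has dimension $\dim J_i$, which gives the lower bound.
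\end{proof}

\end{document}
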